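# Airy wanderers, matrix Riccati diffusions, and Painlevé II formulas for the Tracy–Widom law at every even β

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liechty, Nguyen and Remenik computed the law of the supremum of the Airy process with finitely many wanderers minus a parabola. They conjectured that it is characterized by a PDE of Bloemendal–Virág type. We extend their Fredholm formula to infinitely many wanderers under a sharp summability condition, and we prove their conjecture for every finite number of wanderers. The method also gives a Painlevé II formula for the survival probability of a two-parameter family of matrix Riccati diffusions. In particular, for every even β, the Tracy–Widom law $F_\beta$ is one component of the solution of an explicit linear system of order β/2 with Hastings–McLeod coefficients.

## 1. Introduction

Let $q$ be the Hastings–McLeod solution of $q''=xq+2q^3$, with $q\sim\mathrm{Ai}$ at $+\infty$. Put
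$$v(x)=\int_x^\infty q^2=q'^2-xq^2-q^4,\qquad F_1(x)=\exp\Big(-\frac12\int_x^\infty(v+q)\Big).$$
Let $f(x,w),g(x,w)$ solve the Lax pair
$$\partial_x\binom fg=\begin{pmatrix}0&q\\q&-w\end{pmatrix}\binom fg,\qquad 
\partial_w\binom fg=\begin{pmatrix}q^2&-wq-q'\\-wq+q'&w^2-x-q^2\end{pmatrix}\binom fg \tag{1}$$
with $f(x,0)=g(x,0)=\exp(-\int_x^\infty q)$. Up to the sign of $g$, these are the functions of [B], and they are the ones used in the proofs of [LNR]. Write $\Delta(w)=\prod_{j<k}(w_k-w_j)$ and $\zeta=\frac23x^{3/2}$. Determinants divided by $\Delta$ are extended by continuity to coinciding $w_j$.

### 1.1 Previous results

**The supremum.** Let $a,b$ be lists of positive numbers and let $c$ be their concatenation. The Airy process with wanderers $\mathcal A^{a,b}$ is the top curve of the ensemble whose extended Airy kernel is deformed by $\prod_i(1+z/a_i)/\prod_j(1-z/b_j)$ [AFM, BP]. Dimitrov [D1] constructed it for infinite lists with $\sum1/c_k<\infty$. Set
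$$\mathcal M^{a,b}=\sup_{t\in\mathbb R}\big(\mathcal A^{a,b}(t)-t^2\big).$$
For $0<\eta<\inf c_k$ define
$$G(r;c)=\det(I-H_r)_{L^2(0,\infty)},\qquad H_r(y,y')=\frac1{2\pi i}\int_{\Re z=\eta}e^{2z^3/3-(y+y'+2r)z}\prod_k\frac{c_k+z}{c_k-z}\,dz. \tag{2}$$
The main theorem of Liechty, Nguyen and Remenik [LNR, Thm. 1] states that $\mathbb P(\mathcal M^{a,b}\le r)=G(r;c)$ for finite lists. (They allow entries equal to $\infty$, so the two lists may differ in length.) If $c$ has length $m$, $x=2^{2/3}r$ and $w_j=2^{1/3}c_j$, then [LNR, Thm. 2] states that
$$G=\frac{F_1(x)}{\Delta(w)}\det\big[(w_j+2\partial_x)^i(f-g)(x,w_j)\big]_{0\le i<m,\ 1\le j\le m}. \tag{3}$$

**The PDE.** With $\partial_j=\partial/\partial w_j$, let
$$\mathcal L_{m,n}=n\partial_x+\sum_{j=1}^m\big(\partial_j^2+(x-w_j^2)\partial_j\big)+\sum_{j<k}\frac{2}{w_j-w_k}(\partial_j-\partial_k).$$
In the variables $(x,w)$, Conjecture 1 of [LNR] says that $G$ is the unique bounded solution of $\mathcal L_{m,2m}G=0$ with the boundary conditions in Theorem 2 below. That paper proves the case $m=1$ and checks $m=2,3,4$ by computer algebra.

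**Riccati diffusions.** Let $N_t$ be Brownian motion on $m\times m$ Hermitian matrices, started at $0$, whose generator is the Laplacian of the inner product $\operatorname{tr}(AB)$. Consider
$$dW_t=dN_t+\big((x+nt)I-W_t^2\big)\,dt,\qquad W_0=\operatorname{diag}(w_1,\dots,w_m), \tag{4}$$
up to its explosion time $\tau$. Put $U_{m,n}(x;w)=\mathbb P(\tau=\infty)$.

By [BV2], $U_{m,m}$ is the rank-$m$ spiked Tracy–Widom law for $\beta=2$. By [RRV, BV1] and Brownian scaling, $U_{1,n}(n^{2/3}s;n^{1/3}w)$ is the rank-one spiked law for $\beta=2n$, and
$$F_{2n}(s)=\lim_{w\to\infty}U_{1,n}(n^{2/3}s;w). \tag{5}$$
Painlevé formulas for $U_{m,n}$ with integer $n\ge m$ were known in three cases:

- $n=m$, by Baik [B]; see also [BV2].
- $(m,n)=(1,2)$, by Bloemendal and Virág [BV1].
- $(m,n)=(1,3)$, that is $\beta=6$, by Rumanov [R2], Grava–Its–Kapaev–Mezzadri [GIKM] and Li [Li].

Rumanov [R1] constructed Lax pairs for all even $\beta$. I know of no proved Hastings–McLeod formula for $F_\beta$ with $\beta\ge8$.

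### 1.2 New results

**Theorem 1 (infinitely many wanderers).**

(a) If $\sum1/c_k<\infty$, then $\mathbb P(\mathcal M^{a,b}\le r)=G(r;c)$, with the infinite product in (2). In particular $\mathcal M^{a,b}$ is a.s. finite and its law depends only on the multiset $c$.

For any positive sequence $c$, let $\mathcal M_\nu$ be the supremum for the parameters $c_1,\dots,c_\nu$.

(b) If $\sum c_k^{-3}<\infty$, then $\mathcal M_\nu-\sum_{k\le\nu}1/c_k$ converges in law. The limiting distribution function is (2) with the product replaced by $\prod_k\frac{c_k+z}{c_k-z}e^{-2z/c_k}$.

(c) If $\sum1/c_k=\infty$, then $\mathcal M_\nu\to\infty$ in probability.

**Theorem 2 (the conjecture of [LNR]).** For every $m\ge1$, $G$ is the unique bounded $C^{1,2}$ solution of $\mathcal L_{m,2m}G=0$ on $\{x\in\mathbb R,\ 0<w_1<\dots<w_m\}$ such that

(i) $G\to1$ as $x\to\infty$, uniformly on $\{w_1\ge\delta\}$ for each $\delta>0$;

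(ii) $G\to0$ as $w_1\to0$, uniformly in the other $w_j$ and in $x$ bounded above.

Moreover, $G=\mathbb P(W_t\text{ is positive definite for all }t\ge0)$, where $W$ solves (4) with $n=2m$.

To state the general formula, fix integers $1\le m\le n$. Put $l=n-m$, $p=x+2q^2$, and
$$f_i=(\partial_x+w)^if,\qquad g_i=\partial_x^ig,\qquad \mathbf e=(f_0,\dots,f_{m-1},g_0,\dots,g_{l-1})^T.$$
For $i,k\ge0$, omitting any term with a derivative of negative order, let
$$\alpha_{ik}=i\binom{i-1}kp^{(i-1-k)}-\binom ikv^{(i-k)},\qquad 
\gamma_{ik}=\sum_{s=k}^{i-1}\binom i{s+1}\binom skq^{(i-1-s)}q^{(s-k)}.$$
Let $\mathbf A(x)$ be the $n\times n$ matrix with diagonal blocks of sizes $m$ and $l$, each indexed from $0$, given by
$$\begin{aligned}
(A_{11})_{ik}&=(m-1-i)\delta_{k,i+1}+\alpha_{ik}+l\gamma_{ik},&\quad (A_{12})_{ik}&=l\,q^{(i)}\delta_{k0},\\
(A_{22})_{ik}&=(l-1-i)\delta_{k,i+1}+\alpha_{ik}+m\gamma_{ik},& (A_{21})_{ik}&=m\,q^{(i)}\delta_{k0}.
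\end{aligned}$$
Its entries are polynomials in $x,q,q'$.

**Theorem 3 (Painlevé II formula for all $m\le n$).** The linear system $nY'=-Y\mathbf A$ has an $m\times n$ solution $Y=(Y_1,Y_2)$ on $\mathbb R$, with $Y_1$ square, such that
$$\det Y_1\to1,\qquad Y_1^{-1}Y_2=O\big(e^{-(1-1/n)\zeta}\big)\qquad(x\to+\infty). \tag{6}$$
It is unique up to left multiplication by a constant matrix of determinant one. For all real $x,w_1,\dots,w_m$,
$$U_{m,n}(x;w)=\frac{\det\big[Y(x)\mathbf e(x,w_1),\dots,Y(x)\mathbf e(x,w_m)\big]}{\Delta(w)}. \tag{7}$$

**Corollary 4 (every even β).** Take $m=1$, so that $Y$ is a row vector with first entry $Y_1$. Then for every integer $n\ge1$,
$$F_{2n}(s)=Y_1(n^{2/3}s).$$

For $n=1,2$ these are the classical formulas. For $n=3$, write $Y=F_2^{1/3}(y_0,y_1,y_2)$. Then $(y_0+qy_2,\,2y_2,\,y_1)$ solves exactly the linear system for $(\phi_0,\phi_1,\phi_2)$ in [Li]. The first new case is $\beta=8$, where
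$$\mathbf A=-vI+\begin{pmatrix}0&3q&0&0\\q&0&2&0\\q'&x+4q^2&0&1\\q''&2+13qq'&2x+7q^2&0\end{pmatrix}.$$

Theorem 1 follows fairly quickly from [LNR] and [D2]. The main new ingredient is Lemma 5, on which the other results rest. The martingale method comes from [RRV, BV1, BV2]. Solutions built as polynomial combinations of $f$ and $g$ appear for $\beta=6$ in [GIKM]. Conjugation by $\Delta$ is the classical free-fermion reduction; [FL] uses that reduction for a stationary matrix Riccati equation.

Below, $C$ and $K$ denote constants that may change from line to line.

## 2. Proof of Theorem 1

For $z=\eta+iy$ with $0\le\eta\le c_k/2$,
$$|e^{2z^3/3}|=e^{2\eta^3/3-2\eta y^2},\qquad 
\Big|\frac{c_k+z}{c_k-z}\Big|\le\frac{c_k+\eta}{c_k-\eta}\le e^{2\eta/c_k+\eta^3/c_k^3}. \tag{8}$$
Consider a family of lists with $\sum1/c_k$ bounded. For a small fixed $\eta>0$ we get $|H_r(y,y')|\le Ce^{-\eta(y+y'+2r)}$ uniformly over the family. Hadamard's inequality and dominated convergence in the Fredholm series give two facts.

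- **(G1)** $G\to1$ as $r\to\infty$, uniformly over the family.
- **(G2)** Pointwise convergence of the products in (2) implies convergence of the determinants.

**(a)** We use two results of Dimitrov, whose parameters are the reciprocals of ours. First, adding parameters or decreasing them increases $\mathcal A^{a,b}$ pointwise under a suitable coupling [D2, Thm. 1.13]. Second, the law is continuous in the parameters; in particular, the processes with truncated lists converge to $\mathcal A^{a,b}$ in law, locally uniformly [D2, Prop. 1.12].

The set of continuous paths lying below $r+t^2$ is closed. Hence
$$\limsup_\nu\mathbb P(\mathcal M_\nu\le r)\le\mathbb P(\mathcal M^{a,b}\le r)\le\inf_\nu\mathbb P(\mathcal M_\nu\le r).$$
The formula follows from [LNR, Thm. 1] and (G2), and finiteness follows from (G1).

**(b)** Centering inserts the factors $e^{-2z/c_k}$ in (2). By (8), the resulting partial products converge boundedly on a strip $0\le\Re z\le\eta$. As above, the distribution functions converge to the stated determinant $\widetilde G(r)$, which is continuous, nondecreasing, and tends to $1$ at $+\infty$. It remains to prove $\widetilde G(-\infty)=0$.

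Write its kernel as $H_r(y,y')=h(y+y'+2r)$, where $h(s)=\frac1{2\pi i}\int\Theta(z)e^{-sz}dz$. The function $h$ is real, nonzero, and decays exponentially at $+\infty$. The symbol $\Theta$ is bounded in the strip and has modulus $1$ on $i\mathbb R$.

After integrating against smooth compactly supported functions, we may move the contour to $i\mathbb R$. Plancherel's theorem then gives $\|H_r\|\le1$, and $h*\varphi\in L^2(\mathbb R)$ for every $\varphi\in C_c^\infty$. Since $H_r$ is self-adjoint and $1-\lambda\le e^{-\lambda-\lambda^2/4}$ on $[-1,1]$,
$$\widetilde G(r)\le\exp\Big(-\frac12\int_{2r}^\infty h(s)\,ds-\frac14\int_{2r}^\infty(s-2r)h(s)^2\,ds\Big).$$
As $r\to-\infty$, the second integral is at least a positive multiple of $|r|$. Take for $\varphi$ a probability density supported in $[-1,1]$. By Cauchy–Schwarz, $\int_{2r}^\infty h*\varphi=O(|r|^{1/2})$. So the first integral is at least $-C|r|^{1/2}$ at some $r'\in[r-1,r+1]$. Thus $\widetilde G(r')\to0$, and monotonicity finishes the proof.

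**(c)** Put $\delta_k=\min(1,1/c_k)$ and $c_k'=(1+\delta_1+\dots+\delta_k)/\delta_k\ge c_k$. By the Abel–Dini theorem, $\sum1/c_k'=\infty$ and $\sum(c_k')^{-3}<\infty$. Apply (b) to $c'$ and use monotonicity in the parameters. ∎

## 3. A finite invariant system

Define the operators
$$D=\partial_x,\qquad X=\partial_x+w,\qquad Z=\partial_w+x-w^2,\qquad M=Z\partial_w-w,$$
$$L=M+mX+lD=n\partial_x+\partial_w^2+(x-w^2)\partial_w+(m-1)w.$$
Thus $f_i=X^if$ and $g_i=D^ig$.

**Lemma 5.** $L\mathbf e=\mathbf A\mathbf e$.

*Proof.* The first equation in (1) says $Df=qg$ and $Xg=qf$. Hence
$$X^2f=(w^2+q^2)f+(wq+q')g,\qquad D^2g=(q'-wq)f+(w^2+q^2)g.$$
The second equation in (1) therefore reads
$$Zf=pf-X^2f,\qquad \partial_wg=D^2g-pg.$$
The matrix $\Lambda$ in that equation has trace $w^2-x$ and determinant $v$. By Cayley–Hamilton, $Z\partial_w\binom fg=(\partial_w\Lambda-vI)\binom fg$. Equivalently,
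$$Mf=-Xf-vf,\qquad Mg=-Dg-vg.$$

Direct computation gives
$$[M,X]=Z,\qquad[M,D]=-\partial_w,\qquad[Z,X]=[\partial_w,D]=[X,D]=0.$$
So $MX^i=X^iM+iX^{i-1}Z$ and $MD^i=D^iM-iD^{i-1}\partial_w$. Combining these identities,
$$\begin{aligned}
Lf_i&=(m-1-i)f_{i+1}+iX^{i-1}(pf)-X^i(vf)+lX^i(qg),\\
Lg_i&=(l-1-i)g_{i+1}+iD^{i-1}(pg)-D^i(vg)+mD^i(qf).
\end{aligned}$$

For $\varphi=\varphi(x)$ we have the Leibniz rule $X^i(\varphi u)=\sum_k\binom ik\varphi^{(i-k)}X^ku$, and likewise for $D$. It turns the two middle terms into $\sum_k\alpha_{ik}f_k$ and $\sum_k\alpha_{ik}g_k$ respectively. Since $X^{s+1}g=X^s(qf)$ and $D^{s+1}f=D^s(qg)$, two applications of it give
$$X^i(qg)=q^{(i)}g_0+\sum_{k<i}\gamma_{ik}f_k,\qquad D^i(qf)=q^{(i)}f_0+\sum_{k<i}\gamma_{ik}g_k. \tag{9}$$
The coefficients of $f_m$ in $Lf_{m-1}$ and of $g_l$ in $Lg_{l-1}$ vanish. So the system closes, and its matrix is $\mathbf A$. ∎

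For an $m$-vector $u(x,w)$, write
$$[u]=\frac{\det[u(x,w_1),\dots,u(x,w_m)]}{\Delta(w)}.$$

**Lemma 6.** If $Lu=Q(x)u$ for an $m\times m$ matrix $Q$, then $\mathcal L_{m,n}[u]=(\operatorname{tr}Q)[u]$.

*Proof.* The polynomial $\Delta$ is harmonic, and $\sum_j(x-w_j^2)\partial_j\log\Delta=-(m-1)\sum_jw_j$. Therefore
$$\Delta\,\mathcal L_{m,n}\,\Delta^{-1}=n\partial_x+\sum_j\big(\partial_j^2+(x-w_j^2)\partial_j+(m-1)w_j\big).$$
On the determinant, this operator acts by applying $L$ to one column at a time and summing. That multiplies the determinant by $\operatorname{tr}Q$. ∎

## 4. The diffusion

Since $W_t^2\ge0$, for $t<\tau$ we have
$$W_t\le W_0+N_t+(|x|t+nt^2)I. \tag{10}$$
So explosion can only occur through the smallest eigenvalue.

Let $\tau_R$ be the first time that $\|W_t\|\ge R$. By Girsanov's theorem, on bounded time intervals up to $\tau_R$ the law of $W$ is absolutely continuous with respect to that of $W_0+N$. Hence $W_t$ has simple spectrum for all $0<t<\tau$. By Dyson's formula, the process $(x+nt,\operatorname{spec}W_t)$ has generator $\mathcal L_{m,n}$. We regard functions of the eigenvalues as functions of the matrix.

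The next lemma says that a surviving path is very likely to be positive at late times.

**Lemma 7.** For fixed $x$ and $W_0$, the probabilities $\varepsilon_k=\mathbb P(\tau>k,\ W_k\not\ge I)$, $k\in\mathbb N$, decay exponentially.

*Proof.* We find $\delta>0$ such that, for all sufficiently large $x$:

(A) if $W_0\ge I$, then $\mathbb P(\tau>1,\ W_1\not\ge I)\le Ce^{-\delta x}$;

(B) for every Hermitian $W_0$, $\mathbb P(\tau>1,\ W_1\not\ge I)\le1-\delta$.

The Markov property then gives $\varepsilon_{k+1}\le(1-\delta)\varepsilon_k+Ce^{-\delta k}$ for large $k$, which proves the lemma. Put $\kappa=\sqrt x$.

*Escape upwards.* Suppose $W_0>(y_0-\kappa)I$, where $\kappa^{-1/2}\le y_0\le\kappa$. Define
$$y(t)=\min\big(y_0e^{\kappa t/2},\tfrac54\kappa\big),\qquad E(y_0)=\{\|N_t\|\le y(t)/10\text{ for all }t\le1\}.$$
We claim that on $E(y_0)$ the $C^1$ path $V=W-N$ satisfies $V_t>(y(t)-\kappa)I$ for $t\le1$, $t<\tau$.

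At a first time $t$ of failure there is a unit vector $\omega$ with $V_t\omega=(y-\kappa)\omega$. Comparing left derivatives gives $\omega^*V_t'\omega\le\kappa y/2$. On the other hand,
$$\omega^*V_t'\omega=x+nt-|W_t\omega|^2\ge\kappa^2-\big(|y-\kappa|+y/10\big)^2.$$
The right side is at least $0.9\kappa y$ if $y\le\kappa$, and at least $\frac{55}{64}\kappa^2$ if $\kappa\le y\le\frac54\kappa$. Both bounds exceed $\kappa y/2$, which proves the claim.

For large $\kappa$ we have $y(1)=\frac54\kappa$. So on $E(y_0)$ we get $\tau>1$ and $W_1\ge\frac\kappa8I\ge I$.

Taking $y_0=\kappa$ proves (A), by the Gaussian tail of $\sup_{t\le1}\|N_t\|$. Taking $y_0=K_0\kappa^{-1/2}$, Brownian scaling gives
$$\mathbb P(E(y_0)^c)\le\mathbb P\big(\exists s\ge0:\|N_s\|>K_0e^{s/2}/10\big)+\mathbb P\big(\sup_{t\le1}\|N_t\|>\kappa/8\big).$$
Fix $K_0\ge1$ so that this is at most $1/2$ for large $\kappa$. This proves (B) when $W_0>(K_0\kappa^{-1/2}-\kappa)I$.

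*Escape downwards.* Otherwise there is a unit vector $\omega$ for which $z_t=-\kappa-\omega^*W_t\omega$ satisfies $z_0\ge-K_0\kappa^{-1/2}$. The process $\xi_t=-\omega^*N_t\omega$ is a Brownian motion with variance $2t$. Since $|W\omega|^2\ge(\omega^*W\omega)^2$,
$$dz_t\ge d\xi_t+(2\kappa z_t+z_t^2-n)\,dt\qquad(t\le1,\ t<\tau).$$
On $\{\tau>1\}$, dropping $z_t^2$ gives
$$e^{-\kappa}z_{1/2}\ge z_0+\int_0^{1/2}e^{-2\kappa s}d\xi_s-\frac n{2\kappa}.$$

The integral is a centered Gaussian with variance $(1-e^{-2\kappa})/(2\kappa)$. Consider the event that it exceeds $(K_0+2)\kappa^{-1/2}$ and that $|\xi_t-\xi_{1/2}|\le1$ on $[\frac12,1]$. By independence of increments, this event has probability bounded below uniformly in large $\kappa$.

Suppose that it occurs and that $\tau>1$. Then $z_{1/2}\ge e^\kappa\kappa^{-1/2}\ge5$. On $[\frac12,1]$, the function $\bar z_t=z_t-(\xi_t-\xi_{1/2})-1$ is at most $z_t$ and starts at a value at least $4$. It satisfies $\bar z'\ge\bar z^2$ while $\bar z\ge1$, provided $2\kappa\ge n$. So it blows up by time $3/4$, a contradiction. The event therefore forces $\tau\le1$, and (B) follows. ∎

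## 5. Proof of Theorem 2

**The equation.** Take $l=m$ and $n=2m$. Then $A_{11}=A_{22}$ and $A_{12}=A_{21}$. By Lemma 5, the vector $\mathbf h$ with entries $h_i=f_i-g_i$, $0\le i<m$, satisfies
$$L\mathbf h=(A_{11}-A_{12})\mathbf h,\qquad\operatorname{tr}(A_{11}-A_{12})=-m(v+q).$$
Since $2mF_1'/F_1=m(v+q)$, Lemma 6 gives $\mathcal L_{m,2m}(F_1[\mathbf h])=0$.

By (9),
$$(X+D)h_i=h_{i+1}-q^{(i)}h_0+\sum_{k<i}\gamma_{ik}h_k.$$
By induction, $(w+2\partial_x)^i(f-g)=(X+D)^ih_0$ equals $h_i$ plus a combination of $h_0,\dots,h_{i-1}$ with coefficients depending only on $x$. Row operations in (3) give $G=F_1[\mathbf h]$. Thus $\mathcal L_{m,2m}G=0$.

**Boundary values.** $G$ is a probability, so it is bounded, and (i) follows from (G1). The right side of (3) is smooth on all of $\mathbb R^{1+m}$. It vanishes when $w_1=0$, because $f(x,0)=g(x,0)$. So (ii) holds locally uniformly.

**Representation and uniqueness.** Let $\widehat G$ be any bounded solution satisfying (i) and the locally uniform form of (ii). Let $\sigma$ be the first time the smallest eigenvalue of $W$ reaches $0$. By (10), $\sigma>k$ implies $\tau>k$.

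The process $\widehat G(x+nt;W_t)$ is a bounded local martingale on $[0,\sigma)$, and it tends to $0$ as $t\uparrow\sigma<\infty$. Hence
$$\widehat G(x;w)=\mathbb E\big[\widehat G(x+nk;W_k);\ \sigma>k\big].$$
On $\{W_k\ge I\}$ the integrand tends uniformly to $1$. The rest of the event has probability at most $\varepsilon_k$, which tends to $0$. So $\widehat G=\mathbb P(\sigma=\infty)$, and this applies in particular to $G$.

Finally, the $(1,1)$ entry of (10) shows that for $x\le R$, with $R\geq 0$,
$$G(x;w)\le G(R;w)\le\mathbb P\big(w_1+(N_t)_{11}+(R+n)t>0\text{ for all }t\le1\big).$$
The right side tends to $0$ with $w_1$, which gives (ii) in full. ∎

## 6. Proof of Theorem 3 and Corollary 4

Write $\widetilde O(\varphi)$ for $O(x^K\varphi)$ as $x\to\infty$, for some $K$.

### Step 1. The solution $Y$

All derivatives of $q$ are $\widetilde O(e^{-\zeta})$. Therefore
$$A_{11}=T_m+\widetilde O(e^{-2\zeta}),\qquad A_{22}=T_l+\widetilde O(e^{-2\zeta}),\qquad A_{12},A_{21}=\widetilde O(e^{-\zeta}).$$
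Here $T_d$ is the $d\times d$ matrix whose row $i$ has the entries $d-1-i$, $ix$ and $i(i-1)$ in columns $i+1$, $i-1$ and $i-2$ respectively, and zeros elsewhere.

The substitution $y=\operatorname{diag}(x^{i/2})\tilde y$ turns $ny'=T_dy$ into
$$n\tilde y'=\big(\sqrt x\,J_d+O(1/x)\big)\tilde y,\qquad (J_d)_{i,i+1}=d-1-i,\quad (J_d)_{i,i-1}=i.$$
The matrix $J_d$ is the Sylvester–Kac matrix, with simple eigenvalues $d-1,d-3,\dots,1-d$. Apply Gronwall's inequality in an eigenbasis of $J_d$. It bounds the propagator between $x$ and $s\ge x\ge1$, in either direction, by $Cs^Ke^{(d-1)(\zeta(s)-\zeta(x))/n}$.

Assume $l\ge1$. Since $(m-1)+(l-1)=n-2$, the propagator of $nS'=T_mS-ST_l$ on $m\times l$ matrices satisfies
$$\|\mathcal P(x,s)\|\le Cs^Ke^{(1-2/n)(\zeta(s)-\zeta(x))}\qquad(s\ge x\ge1). \tag{11}$$

Where $Y_1$ is invertible, put $S=Y_1^{-1}Y_2$. The system $nY'=-Y\mathbf A$ is then equivalent to
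$$nY_1'=-Y_1(A_{11}+SA_{21}),\qquad nS'=T_mS-ST_l+\mathcal R(x,S), \tag{12}$$
where
$$\mathcal R=(A_{11}-T_m)S-S(A_{22}-T_l)+SA_{21}S-A_{12}.$$
On $\{\|S\|\le1\}$, both $\mathcal R$ and its Lipschitz constant in $S$ are $\widetilde O(e^{-\zeta})$. Consider the integral equation
$$S(x)=-\frac1n\int_x^\infty\mathcal P(x,s)\,\mathcal R(s,S(s))\,ds. \tag{13}$$
By (11), for large $x_0$ its right side is a contraction on the unit ball of bounded continuous functions on $[x_0,\infty)$. The fixed point solves the second equation of (12), and
$$S=\widetilde O(e^{-\zeta}). \tag{14}$$

Since $\operatorname{tr}T_m=0$, we have $\operatorname{tr}(A_{11}+SA_{21})=\widetilde O(e^{-2\zeta})$. So a fundamental solution $Y_1$ of the first equation of (12) can be normalized to have $\det Y_1=1+\widetilde O(e^{-2\zeta})$. Then $Y=(Y_1,Y_1S)$ satisfies (6), and it extends to $\mathbb R$ because the system is linear.

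Conversely, (6) and (11) imply $\mathcal P(x,s)S(s)\to0$ as $s\to\infty$. So any solution satisfying (6) also satisfies (13) for large $x$. This determines $S$, and then determines $Y_1$ up to a constant left factor of determinant one. If $l=0$, omit $S$ throughout.

### Step 2. Estimates on $f$ and $g$

Put $\theta=w^3/3-xw$. For each $R$ we claim:
$$|f|+|g|\le C\quad(w\ge0),\qquad |f|+|g|\le Ce^\theta\quad(w\le0),\qquad\text{for }x\ge-R; \tag{15}$$
$$|f-1|\le Ce^{-\zeta}\qquad(x\ge1,\ w\ge0); \tag{16}$$
$$f\to1,\qquad g_j\to0\qquad(w\to+\infty,\ x\text{ and }j\text{ fixed}). \tag{17}$$

We quote the following from [B, Thms. 1.1 and 1.2, Lemma 1.4 and the remark after it]. First,
$$(f,g)(x,w)=e^\theta(g,f)(x,-w).$$
Next, let $B$ have kernel $\mathrm{Ai}(x+y+y')$ on $L^2(0,\infty)$; the operator $I-B^2$ is invertible. Put $\phi_1=(I-B^2)^{-1}\mathrm{Ai}(x+\cdot)$ and $\phi_2=B\phi_1$. Then for $w>0$,
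$$f=1-\langle\phi_1,\psi\rangle,\qquad g=\psi(0)+\langle\phi_2,\psi\rangle,$$
where, for $0<\eta<w$,
$$\psi(y)=\frac1{2\pi i}\int_{\Re z=\eta}\frac{e^{z^3/3-(x+y)z}}{w-z}\,dz=\int_0^\infty e^{-ws}\mathrm{Ai}(x+y-s)\,ds.$$

The operator $B$ maps $L^2$ to $L^1$, and $\phi_1=\mathrm{Ai}(x+\cdot)+B\phi_2$. So $\phi_1,\phi_2$ are smooth $L^1$-valued functions of $x$, with norms $O(e^{-\zeta})$ as $x\to\infty$.

Since $\mathrm{Ai}$ has a bounded primitive, integration by parts bounds $\|\psi\|_\infty$ uniformly in $x$ and in $w>0$. This proves (15) and (16). The contour formula with $\eta=1$ gives $\|\partial_x^j\psi\|_\infty=O(1/w)$, which proves (17).

### Step 3. Estimates on the determinant

Let $U=[Y\mathbf e]$ be the right side of (7), and order $w_1\le\dots\le w_m$. Write $w^\pm=\max(\pm w,0)$. We claim that
$$|U|\le C\,\frac{(2+|x|+w_m^+)^K}{1+w_1^-}\qquad(x\ge-R), \tag{18}$$
$$|U-1|\le C(x+w_m)^Ke^{-\zeta}\qquad(x\ge x_0,\ w_1\ge0). \tag{19}$$

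Column operations show that $[u]$ is the determinant of the divided differences $u_i[w_1,\dots,w_j]$. Its first column is $u(x,w_1)$. Each entry of column $j$ equals $\partial_w^{j-1}u_i/(j-1)!$ at some point of $[w_1,w_m]$.

For $x\ge x_0$ we have $U=(\det Y_1)[u]$, where $u_i=f_i+\sum_jS_{ij}g_j$. Consider the expressions $Pf+Qg$ with $P,Q$ in the ideal $(q,q')$ of $\mathbb R[x,w,q,q']$. By (1) and the Painlevé equation, this class contains $\partial_xf$ and $\partial_wf$. It is stable under $\partial_x$, $\partial_w$ and multiplication by $w$. So it contains $\partial_w^kf_i-(\partial_w^kw^i)f$.

Also, $\partial_w^kg_j$ is a combination of $f$ and $g$ with coefficients in $\mathbb R[x,w,q,q']$. Together with (14), this gives for $i,k<m$
$$|\partial_wf|+\big|\partial_w^ku_i-(\partial_w^kw^i)f\big|\le C(x+|w|)^Ke^{-\zeta}(|f|+|g|). \tag{20}$$
The determinant of divided differences of $1,w,\dots,w^{m-1}$ is $1$. So (15), (16) and (20) give (19).

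For (18), the key point is that $\max_{w\le0}\theta=\zeta$. By (15), $e^{-\zeta}(|f|+|g|)$ is therefore bounded on the whole real $w$-axis. Integrating the bound (20) on $\partial_wf$ from $w=0$ gives $|f|\le C(x+|w|)^K$. Using (20) again,
$$|\partial_w^ku_i|\le C(x+|w|)^K\qquad(w\in\mathbb R).$$
For $w\le-\sqrt{6x}$ we have $\theta\le-|w|^3/6$, so there
$$|u_i|\le C(x+|w|)^Ke^{-|w|^3/6}.$$
If $w_1\le-\sqrt{6x}$, use this last bound in the first column. Otherwise $w_1^-\le\sqrt{6x}$, and powers of $1+w_1^-$ are absorbed in $x^K$. This proves (18) for $x\ge x_0$.

For $x\in[-R,x_0]$ take $u=Y\mathbf e$. The matrix $Y$ is bounded there, so (1) and (15) give $|\partial_w^ku_i|\le C(1+|w|)^Ke^{-(w^-)^3/6}$. Again (18) follows.

### Step 4. Identification

By Lemma 5, $L(Y\mathbf e)=(nY'+Y\mathbf A)\mathbf e=0$. By Lemma 6, $\mathcal L_{m,n}U=0$. The function $U$ is continuous, and the spectrum of $W_t$ is simple for $t>0$. So Itô's formula and bounded convergence give
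$$U(x;w)=\mathbb E\,U\big(x+n(k\wedge\tau_R);W_{k\wedge\tau_R}\big).$$

By (10) and (18), the integrand is dominated, uniformly in $R$, by a polynomial in $\sup_{t\le k}\|N_t\|$. On $\{\tau\le k\}$, the smallest eigenvalue of $W_{\tau_R}$ equals $-R$ for large $R$, so the integrand tends to $0$ by (18). Letting $R\to\infty$,
$$U(x;w)=\mathbb E\big[U(x+nk;W_k);\ \tau>k\big].$$

Split this expectation according to whether $W_k\ge I$. On that event use (19). On its complement use (18) and Cauchy–Schwarz. By (10), all the moments involved grow at most polynomially in $k$. Thus for large $k$,
$$|U(x;w)-\mathbb P(\tau>k)|\le Ck^K\big(e^{-\zeta(x+nk)}+\varepsilon_k^{1/2}\big).$$
By Lemma 7 the right side tends to $0$. Hence $U=U_{m,n}$, which proves Theorem 3.

For $m=1$, formula (7) reads $U_{1,n}=Y_1f+\sum_j(Y_2)_jg_j$. By (17) this tends to $Y_1(x)$ as $w\to\infty$. Corollary 4 now follows from (5). ∎

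## References

- [AFM] M. Adler, P. Ferrari, P. van Moerbeke, *Airy processes with wanderers and new universality classes*, Ann. Probab. 38 (2010).
- [B] J. Baik, *Painlevé formulas of the limiting distributions for nonnull complex sample covariance matrices*, Duke Math. J. 133 (2006); arXiv:math/0504606.
- [BP] A. Borodin, S. Péché, *Airy kernel with two sets of parameters in directed percolation and random matrix theory*, J. Stat. Phys. 132 (2008).
- [BV1] A. Bloemendal, B. Virág, *Limits of spiked random matrices I*, Probab. Theory Related Fields 156 (2013); arXiv:1011.1877.
- [BV2] A. Bloemendal, B. Virág, *Limits of spiked random matrices II*, Ann. Probab. 44 (2016); arXiv:1109.3704.
- [D1] E. Dimitrov, *Airy wanderer line ensembles*, arXiv:2408.08445.
- [D2] E. Dimitrov, *Structural properties of the Airy wanderer line ensembles*, arXiv:2512.20593.
- [FL] Y. Fyodorov, P. Le Doussal, *Exact spectral integrability of a finite-channel random Schrödinger operator: from fermionization of the Dyson–Riccati gas to Kontsevich integral*, arXiv:2610.27154.
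- [GIKM] T. Grava, A. Its, A. Kapaev, F. Mezzadri, *On the Tracy–Widom$_\beta$ distribution for β = 6*, SIGMA 12 (2016), 105.
- [Li] Y. Li, *On the open question of the Tracy–Widom distribution of β-ensemble with β = 6*, arXiv:1812.00522.
- [LNR] K. Liechty, G. B. Nguyen, D. Remenik, *Airy process with wanderers, KPZ fluctuations, and a deformation of the Tracy–Widom GOE distribution*, arXiv:2009.07781.
- [R1] I. Rumanov, *Classical integrability for beta-ensembles and general Fokker–Planck equations*, arXiv:1306.2117.
- [R2] I. Rumanov, *Painlevé representation of Tracy–Widom$_\beta$ distribution for β = 6*, arXiv:1408.3779.
- [RRV] J. Ramírez, B. Rider, B. Virág, *Beta ensembles, stochastic Airy spectrum, and a diffusion*, J. Amer. Math. Soc. 24 (2011).
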